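\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\title{The space of stability conditions on the local projective plane is contractible}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newenvironment{pf}{\begin{proof}}{\end{proof}}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\P}{\mathcal{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
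\newcommand{\PP}{\mathbb{P}}
\newcommand{\GLt}{\widetilde{\operatorname{GL}}{}^+_2(\R)}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}

\begin{document}

\begin{abstract}
Let $X$ be the total space of the canonical bundle of $\PP^2$. We prove that the whole space $\Stab(X)$ of stability conditions with the support property is contractible, and hence diffeomorphic to $\R^6$. The vanishing of the higher homotopy groups comes from a general theorem: if a triangulated category has Grothendieck group $\Z^n$ with $n\geq 2$, then no covering space of its stability manifold has homology above degree $n-2$.
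\end{abstract}

\maketitle

\section{Introduction}

Let $X=\OO_{\PP^2}(-3)$, and let $\D$ be the bounded derived category of coherent sheaves on $X$ supported on the zero section. Bridgeland \cite[Theorem 1.1]{B} constructed a connected open subset $\Stab^0(X)$ of the space $\Stab(X)$ of stability conditions on $\D$, glued from regions labelled by an affine braid group. Bayer and Macr\`i \cite{BM} described the connected component $\Stab^\dagger(X)$ containing this subset and proved that it is simply-connected. This left open the higher homotopy groups of the component, and the existence of other components. In this paper we settle both questions.

Contractibility cannot be expected for formal reasons. Stability manifolds can have infinitely many components \cite{No}, and nonzero homotopy groups in every degree \cite{HR}. The closest positive results are those of Li \cite{Li} for the principal component for $\PP^2$ itself, and of Bayer and Bridgeland \cite{BB}, completed by Ouchi \cite{Ou}, for K3 surfaces of Picard rank one. Contractibility of the distinguished component for all K3 surfaces has been announced by Fan, Lee and Li \cite{FLL}. For K3 surfaces the central charge is a covering map onto its image, whereas for $X$ it is not \cite{BM}.

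Throughout, stability conditions are required to have the support property. Thus $\Stab(X)$ is the union of the three-dimensional components of the space of locally-finite stability conditions considered in \cite{B}.

\subsection{}
The main result is as follows.

\begin{thm}
\label{one}
The space $\Stab(X)$ is contractible. In particular it is equal to $\Stab^\dagger(X)$. As a smooth manifold it is diffeomorphic to $\R^6$.
\end{thm}

Bayer and Macr\`i computed the group of autoequivalences preserving $\Stab^\dagger(X)$ and conjectured that there are no others. Theorem \ref{one} and \cite[Theorem 3]{BM} give
\[\Aut(\D)\cong \Z\times\Gamma_1(3)\times\Aut(\hat X),\]
where $\hat X$ is the completion of $X$ along the zero section. It also follows that their embedding \cite[Theorem 4]{BM} of the universal cover of the stringy K\"ahler moduli space into $\Stab(X)$ is a homotopy equivalence.

\subsection{}
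Our treatment of the higher homotopy groups uses nothing about $X$ except that $\K(\D)\cong\Z^3$. Let $\D$ for the moment be any essentially small triangulated category, and let $\Stab(\D)$ be the space of stability conditions with respect to a surjection $\K(\D)\to\Lambda\cong\Z^n$.

\begin{thm}
\label{two}
Assume that $n\geq 2$, and that every finite length heart of a bounded t-structure on $\D$ has exactly $n$ simple objects; the second condition is automatic if $\K(\D)=\Lambda$. Then every covering space $\Sigma$ of $\Stab(\D)$ satisfies
\[H_k(\Sigma,\Z)=0\quad\text{for all }k\geq n-1.\]
\end{thm}

In Section \ref{sharp} we show that in this generality the bound is sharp for every $n$, and that the condition on hearts cannot be dropped.

\begin{cor}
\label{three}
If $\K(\D)=\Lambda$ has rank two then every component of $\Stab(\D)$ is contractible. If it has rank three then every component is aspherical.
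\end{cor}

Theorem \ref{two} applies to the canonical bundle of any del Pezzo surface, where it says that there is no homology above the Picard rank of the surface. One would like to know that all these spaces are contractible. We prove this only for $\PP^2$.

The proof of Theorem \ref{two} has two steps. A pseudoconvexity argument shows that the only possible source of homology in degree $\geq n-1$ is a collection of $(n-1)$-cells, corresponding to finite length hearts. A maximum principle for the cohomological amplitude of an object then shows that no combination of these cells is a cycle. The use of amplitude as a measure of complexity is borrowed from \cite{BB} and from Hara and Wemyss \cite{HW}.

\subsection{}
Connectedness does use the geometry of $X$. In Section \ref{points} we let a point of $X$ move into the zero section and take the stable limit of its structure sheaf, by the method of Langton \cite{La} and Abramovich and Polishchuk \cite{AP}. The argument of Bridgeland, King and Reid \cite{BKR} turns these limits into an autoequivalence $\Phi$, and shows that every component has the form $\Phi(\Stab^\dagger(X))$. This is the analogue of the theorem of \cite{Ou}.

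In Section \ref{plane} we transfer $\Phi$ to a K3 double cover of $\PP^2$, using Orlov's theorem \cite{Or} on singularity categories. There it can be undone by the results of \cite{BB}. A computation with minimal free resolutions then shows that $\Phi$ preserves $\Stab^\dagger(X)$.

\section{Homology of spaces of stability conditions}

In this section we prove Theorem \ref{two}. We keep its hypotheses, and fix a connected covering space $\Sigma$ of a component of $\Stab(\D)$.

\subsection{Deformations}

We write $\sigma=(Z,\P)$ for a stability condition \cite{B1}, and $[E]\in\Lambda$ for the class of an object. If $E$ has Harder-Narasimhan factors $F_j$, then $\phi^\pm(E)$ are their extreme phases and $m(E)=\sum|Z(F_j)|$ is the mass. Fix a Euclidean norm on $\Lambda_\R$ and give $\Hom(\Lambda,\C)$ the operator norm. The support property says that
\[c(\sigma)=\inf\big\{|Z(E)|/\|[E]\| : E\text{ is semistable}\big\}>0.\]
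In particular, semistable objects of bounded mass have only finitely many classes. The function $c$ is continuous. For a fixed object, semistability is a closed condition on $\sigma$ and stability is an open one \cite[Section 3]{BM}.

The simply-connected group $\GLt$ acts on $\Sigma$, and so does its subgroup $\C$, whose element $\lambda$ multiplies $Z$ by $e^\lambda$. For any $E\neq0$ the function $\log m(E)+i\pi\phi^+(E)$ is continuous and $\C$-equivariant. Hence $\Sigma$ is homeomorphic to $\C\times(\Sigma/\C)$, and $\Sigma/\C$ is a Hausdorff complex manifold. The central charge gives local isomorphisms
\[\ZZ\colon\Sigma\lra\Hom(\Lambda,\C)\setminus\{0\},\qquad \Sigma/\C\lra\PP^{n-1}.\]

\begin{lemma}
\label{radius}
The number $c(\sigma)$ is the radius of the largest open ball centred at $Z$ over which $\ZZ$ has a continuous section through $\sigma$.
\end{lemma}

\begin{pf}
The quadratic form $|Z(\gamma)|^2-c(\sigma)^2\|\gamma\|^2$ is nonnegative on semistable classes, and is negative definite on $\ker Z'$ whenever $\|Z'-Z\|<c(\sigma)$. By the deformation theorem \cite[Proposition A.5]{BMS}, the ball of radius $c(\sigma)$ therefore lifts.

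For the converse we recall why $\P(1)$ is constant along a path on which $\Im Z$ is constant. Let $(Z,\P)$ and $(Z',\P')$ be points of the path at distance less than $1/4$. Given $E\in\P(\leq1)$, take a triangle $F\to E\to G$ with $F\in\P'(>1)$ and $G\in\P'(\leq1)$. Then $F$ lies in $\P'((1,5/4))$. Being an extension of $E$ by $G[-1]$, it also lies in $\P((3/4,1])$. Since $\Im Z(F)=\Im Z'(F)$, this forces $F=0$. By symmetry the two hearts agree, and hence $\P(1)=\P'(1)$.

Now suppose that a ball of radius $r>c(\sigma)$ lifts. Take a semistable object $E$ with $|Z(E)|<r\|[E]\|$, and rotate so that $E\in\P(1)$. Let $\xi$ be the real linear form of norm $1/\|[E]\|$ with $\xi(E)=1$. The path $Z_t=Z-tZ(E)\xi$, for $0\leq t\leq1$, lies in the ball and has constant imaginary part. So $E$ is still semistable at its endpoint, although $Z_1(E)=0$. This is a contradiction.
\end{pf}

\subsection{Pseudoconvexity}

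The minimisation in the next proof is a form of the split attractor flow of the physics literature.

\begin{prop}
\label{stein}
The manifold $\Sigma/\C$ is Stein.
\end{prop}

\begin{pf}
We first show that $-\log c$ is plurisubharmonic. Let $\sigma_z$, for $|z|\leq1$, be a closed holomorphic disc in $\Sigma$, and let $h$ be a polynomial with $-\log c(\sigma_z)\leq\Re h(z)$ for $|z|=1$. We must prove the same inequality for $|z|<1$. Acting on $\sigma_z$ by $h(z)\in\C$ we may assume that $h=0$.

Suppose that the inequality fails. Then for some $\kappa<1$ the following set $\Omega$ is nonempty: it consists of the pairs $(z,\gamma)$ such that $\gamma$ is the class of a $\sigma_z$-semistable object and $|Z_z(\gamma)|\leq\kappa\|\gamma\|$. Note that $|z|<1$ on $\Omega$.

The set $\Omega$ is closed. Indeed, let $z_k\to z$, and let $E_k$ be $\sigma_{z_k}$-semistable of class $\gamma$. With respect to $\sigma_z$, the masses of the $E_k$ are bounded and $\phi^+(E_k)-\phi^-(E_k)\to0$. Their Harder-Narasimhan factors have finitely many classes, so $E_k$ is $\sigma_z$-semistable for large $k$. As $c$ is bounded below on the disc, it follows that $|Z_z(\gamma)|$ is a proper function on $\Omega$.

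Among the points where this function is minimal choose $(z,\gamma)$ with $|z|$ maximal, and let $E$ be $\sigma_z$-semistable of class $\gamma$. The classes $\gamma_j$ of its stable factors satisfy
\[\sum|Z_z(\gamma_j)|=|Z_z(\gamma)|\leq\kappa\sum\|\gamma_j\|,\]
so some $(z,\gamma_j)$ lies in $\Omega$. By minimality $E$ is stable, and so it remains stable for all $z'$ near $z$. If the holomorphic function $z'\mapsto Z_{z'}(\gamma)$ is nonconstant we can decrease its modulus, and if it is constant we can increase $|z|$. In either case we remain in $\Omega$, contradicting the choice of $(z,\gamma)$.

By Lemma \ref{radius}, $c$ is the boundary distance of the Riemann domain $\Sigma/2\pi i\Z$ over $\C^n$. This domain is therefore Stein by Oka's theorem \cite[Chapter 2]{JP}. The inverse image in $\Sigma/\C$ of an affine chart $\{Z(\gamma)\neq0\}$ of $\PP^{n-1}$ is isomorphic to the closed submanifold $\{Z(\gamma)=1\}$ of $\Sigma/2\pi i\Z$, and so is also Stein. By the theorem of Fujita and Takeuchi \cite{Fu,Ta}, a connected, locally Stein, unramified domain over $\PP^{n-1}$ is either Stein or $\PP^{n-1}$ itself. In the second case $\Sigma$ would be a nontrivial connected covering of $\C^n\setminus\{0\}$, which is impossible for $n\geq2$.
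\end{pf}

Call a stability condition \emph{degenerate} if $Z(\Lambda)$ lies in a real line. Let $\Delta\subset\Sigma$ be the closed subset of degenerate points.

\begin{cor}
\label{complement}
One has $H_k(\Sigma\setminus\Delta,\Z)=0$ for $k\geq n-1$.
\end{cor}

\begin{pf}
Let $N\subset\Sigma$ be the locus where $\Re Z$ and $\Im Z$ are orthogonal and of equal length. If $Z$ is not degenerate, there are unique $a>0$ and $b\in\R$ such that $a\Re Z+b\Im Z$ and $\Im Z$ have this property. So the action of $\GLt$ gives a homeomorphism $\Sigma\setminus\Delta\cong\R^2\times N$, and $\Sigma\setminus\Delta$ is homotopy equivalent to $N/\C$.

Now $N/\C$ is the inverse image in $\Sigma/\C$ of a smooth quadric in $\PP^{n-1}$. It is thus a Stein manifold of dimension $n-2$, and has no homology above that degree \cite{AF}.
\end{pf}

\subsection{Degenerate stability conditions}

The phases of a degenerate stability condition lie in a single coset $\phi+\Z$. Thus $\A=\P(\phi)$ is a finite length heart, well-defined up to shift. By hypothesis it has $n$ simple objects $S_1,\dots,S_n$, whose classes must be a basis of $\Lambda$.

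Let $U(\A)\subset\Stab(\D)$ be the set on which all the $S_j$ are semistable, with phases $\phi_j$ satisfying $|\phi_i-\phi_j|<1$. At any such point $\A=\P((\psi,\psi+1])$ for some $\psi$. Conversely, any choice of $n$ numbers $Z(S_j)$ in the upper half-plane defines a stability condition with heart $\A$. So $U(\A)$ is open, and the masses and phases of the $S_j$ give a diffeomorphism
\begin{equation}
\label{chart}
U(\A)\cong\R_{>0}^n\times\{(\phi_1,\dots,\phi_n)\in\R^n:|\phi_i-\phi_j|<1\}.
\end{equation}
In particular $U(\A)$ is contractible. Its degenerate points are given by $\phi_1=\dots=\phi_n$.

It follows that $\Delta\subset\Sigma$ is a closed submanifold of real codimension $n-1$ with contractible components $\Delta_\alpha$. Each $\Delta_\alpha$ determines a heart $\A_\alpha$ up to shift, together with a lift $U_\alpha\subset\Sigma$ of $U(\A_\alpha)$ such that $U_\alpha\cap\Delta=\Delta_\alpha$. Let $\ell_\alpha\subset U_\alpha\setminus\Delta_\alpha$ be an oriented $(n-2)$-sphere linking $\Delta_\alpha$.

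Suppose that one simple object $S$ of $\A_\alpha$ has been chosen, and number the simples so that $S=S_n$. Define
\[W(\alpha,S)=\{\phi_1=\dots=\phi_{n-1}<\phi_n\}\subset U_\alpha.\]

\begin{lemma}
\label{wall}
The set $W(\alpha,S)$ is a closed, co-orientable submanifold of $\Sigma\setminus\Delta$ of real codimension $n-2$. Its intersection number with $\ell_\alpha$ is $\pm1$.
\end{lemma}

\begin{pf}
Everything but closedness can be read off from \eqref{chart}. For closedness it is enough to work in $\Stab(\D)$, because $W(\alpha,S)$ is a component of the inverse image of the corresponding subset there. At a limit point the $S_j$ are semistable, with
\[\phi_1=\dots=\phi_{n-1}\leq\phi_n\leq\phi_1+1.\]
If either inequality is an equality then the limit point is degenerate.
\end{pf}

\subsection{A maximum principle}

\begin{prop}
\label{free}
For any finite nonempty set $J$ of components of $\Delta$, there exist $\alpha\in J$ and a simple object $S\in\A_\alpha$ such that $W(\alpha,S)$ is disjoint from $U_\beta$ for all $\beta\in J\setminus\{\alpha\}$.
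\end{prop}

\begin{pf}
Pick $\alpha_0\in J$ and let $E$ be the sum of the simple objects of $\A_{\alpha_0}$. Then $\Hom^{<0}(E,E)=0$. For $\beta\in J$, let $w(\beta)$ be the difference between the largest and smallest degrees in which $E$ has cohomology with respect to $\A_\beta$. Choose $\alpha\in J$ maximising $w$, taking $\alpha=\alpha_0$ if the maximum is zero.

Let $H^a(E)$ and $H^b(E)$, with $a\leq b$, be the extreme nonzero cohomology objects with respect to $\A_\alpha$. We claim that there are a simple subobject $S\subset H^a(E)$ and a simple quotient $H^b(E)\to S'$ with $S\not\cong S'$. If $a=b$ this holds because $\alpha=\alpha_0$ and $n\geq2$. If $a<b$ then any choice will do, since
\[\Hom(H^b(E),H^a(E))=\Hom(E,E[a-b])=0.\]
In particular there are nonzero maps
\begin{equation}
\label{ends}
S[-a]\lra E,\qquad E\lra S'[-b].
\end{equation}

Suppose that $(Z,\P)$ lies in $W(\alpha,S)\cap U_\beta$ with $\beta\in J$. Here $S$ has phase $\phi_n$, and the other simples of $\A_\alpha$, including $S'$, have phase $\phi_1$. After shifting $\A_\beta$ we have $\A_\beta=\P((\psi,\psi+1])$ with $\phi_1\leq\psi<\phi_1+1$.

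If $\psi<\phi_n$ then $S$ and $S'[1]$ lie in $\A_\beta$. By \eqref{ends}, $E$ then has cohomology with respect to $\A_\beta$ in some degree $\leq a$ and in some degree $\geq b+1$. This contradicts the maximality of $w(\alpha)$. So $\psi\geq\phi_n$, and $\A_\beta=\A_\alpha[1]$. Then $U_\alpha$ and $U_\beta$ are intersecting lifts of the same contractible set, and hence $\beta=\alpha$.
\end{pf}

\begin{proof}[Proof of Theorem \ref{two} and Corollary \ref{three}]
By the Thom isomorphism, $H_k(\Sigma,\Sigma\setminus\Delta)$ vanishes for $k\neq n-1$, and is free on the components of $\Delta$ for $k=n-1$. So Corollary \ref{complement} gives $H_k(\Sigma)=0$ for $k\geq n$, and identifies $H_{n-1}(\Sigma)$ with the group of relations
\[\sum_{\alpha\in J}n_\alpha[\ell_\alpha]=0\quad\text{in }H_{n-2}(\Sigma\setminus\Delta).\]
Suppose given such a relation, with $J$ finite and nonempty and all $n_\alpha\neq0$. Intersecting it with the submanifold $W(\alpha,S)$ of Proposition \ref{free} gives $n_\alpha=0$ by Lemma \ref{wall}, a contradiction. This proves the theorem.

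If $n\leq3$, the universal cover of each component is therefore acyclic, and hence contractible. If $n=2$, the vanishing of $H_1$ for all coverings shows in addition that every cyclic subgroup of the fundamental group is trivial.
\end{proof}

\subsection{Sharpness}
\label{sharp}

For $n=2$ there is nothing to show, so let $n\geq3$. Consider
\[M=\{u\in\C^{n-1}:e^{u_1}+\dots+e^{u_{n-1}}=1\}.\]
This is the universal abelian cover of the complement of $n-1$ general hyperplanes in $\C^{n-2}$. By Hattori's theorem \cite{Ha} it is homotopy equivalent to the $(n-2)$-skeleton of the cubical tiling of $\R^{n-1}$, so $H_{n-2}(M)\neq0$.

Let $\D_0$ be the derived category of an elliptic curve, with numerical Grothendieck group $\Lambda_0=\Z^2$, and let $\delta\in\Lambda_0$ be the class of a point. Let $\D$ be the orthogonal sum of $\D_0$ and $n-1$ copies of $\D^b(\C)$. Put $\Lambda=\Lambda_0\oplus\Z^{n-2}$, and give the $n-1$ exceptional objects the classes
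\[e_1,\ \dots,\ e_{n-2},\ \delta-e_1-\dots-e_{n-2}.\]
A stability condition on $\D$ consists of one on each summand, subject to a single linear relation on the central charges. Since $Z(\delta)$ never vanishes on $\Stab(\D_0)$ we get $\Stab(\D)\cong\Stab(\D_0)\times M$. There are no finite length hearts, because $\K(\D)$ has torsion. So Theorem \ref{two} applies and its bound is attained.

Taking instead $\D_0=\D^b(\C)$ and $\Lambda_0=\Z\delta$ gives a lattice of rank $n-1$ for which $H_{n-2}\neq0$. Thus the condition on hearts is needed.

\section{Stable limits of points}
\label{points}

From now on $\D$ is the category attached to $X=\OO_{\PP^2}(-3)$. In this section we show that every component of $\Stab(X)$ is the image of $\Stab^\dagger(X)$ under an autoequivalence of a special kind.

\subsection{Notation}

Put $A=\C[x_1,x_2,x_3]$ and $R=\bigoplus_k A_{3k}$. The open subset $X^\circ=X\setminus\PP^2$ is the complement of the origin in $\operatorname{Spec}R$. The bundle $\V=\OO_X\oplus\OO_X(1)\oplus\OO_X(2)$ is tilting. It identifies $\D^b(X)$ with the derived category of the $R$-algebra $B=\End(\V)$, whose modules are the $\Z/3$-graded $A$-modules. The nilpotent modules of finite length form a heart $\A\subset\D$. Its three simples $S_i$ are spherical, with $S_0=\OO_{\PP^2}$, and their Ext-quiver is an oriented triangle with triple arrows \cite[Section 2.2]{B}.

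The Serre functor of $\D$ is $[3]$. We have $\K(\D)=\Z^3$, and the class $\delta=\sum[S_i]$ of a point is primitive. We need the following parts of \cite[Theorems 1, 2, 3 and 2.5]{BM}.

\begin{thm}[Bayer--Macr\`i]
\label{bm}
Let $\Stab^\dagger(X)$ be the component containing the stability conditions with heart $\A$. It is simply-connected, and is preserved by the shift and by the spherical twist $T_{S_0}$. It contains every stability condition for which the sheaves $\OO_x$, $x\in\PP^2$, are stable of the same phase.
\qed
\end{thm}

A \emph{family} over a smooth variety $T$ will mean an object of $\D^b(T\times X)$ whose support is proper over $T$. Fibres are taken in the derived sense. The group $\Gamma=\PGL(3,\C)\times\C^*$ acts on $X$, with the second factor rescaling the fibres. It acts trivially on $\K(\D)$.

We shall use Ikeda's theorem \cite[Proposition 3.3]{Ik} that for each real $s$ the function
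\[m_s(E)=\sum_j|Z(F_j)|\,e^{s\phi(F_j)},\]
summed over the Harder-Narasimhan factors, satisfies $m_s(E)\leq m_s(F)+m_s(G)$ for every triangle $F\to E\to G$. The next lemma is a local version of \cite[Theorem 3.5.1]{Po}.

\begin{lemma}
\label{invariant}
The group $\Gamma$ fixes every point of $\Stab(X)$.
\end{lemma}

\begin{pf}
It is enough to treat a subgroup $H$ isomorphic to $\C$ or $\C^*$. Take $0\neq E\in\P(\phi)$ and put $\mu=(e^{-\phi}m_1+e^{\phi}m_{-1})/2$. This is subadditive, and $\mu(F)\geq|Z(F)|$ with equality only if $F\in\P(\phi)$.

Extend the family $(h^*E)_{h\in H}$ to a family $\E$ over $\PP^1$ supported on $\PP^1\times\PP^2$. Let $V_k\in\D$ be the pushforward to $X$ of $\E\otimes\OO_{\PP^1}(k)$. An effective divisor of degree $k$ on $H$ gives a map $V_0\to V_k$. For $k$ times the identity its cone is an extension of $k$ copies of $E$. For distinct points $h_1,\dots,h_k$ its cone is $\bigoplus h_j^*E$. Comparing the two gives
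\[\sum_{j=1}^k\big(\mu(h_j^*E)-|Z(E)|\big)\leq\mu(V_0)+\mu(V_0[1]).\]
The terms are nonnegative and the bound is independent of $k$. So $h^*E\in\P(\phi)$ for all but countably many $h$.

Now fix $h_0\in H$. We can choose $h$ so that $h^*h_0^*E\in\P(\phi)$, and so that $h^*$ takes each Harder-Narasimhan factor of $h_0^*E$ to a semistable object of the same phase as that factor. It follows that $h_0^*E\in\P(\phi)$.
\end{pf}

\subsection{Semistable reduction}

Fix a fibre $\AA^1\subset X$ of the projection to $\PP^2$, with co-ordinate $t$. A \emph{model} is a family $\E$ over $\AA^1$, together with an isomorphism over $t\neq0$ with the structure sheaf of the graph of $\AA^1\to X$. Its central fibre $E$ lies in $\D$. It has class $\delta$, because the numbers $\chi(\OO_X(j),-)$ are constant in families.

\begin{prop}
\label{langton}
For every $\sigma\in\Stab(X)$ there is a model whose central fibre is semistable.
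\end{prop}

\begin{pf}
Start with any model $\E_0$. Given $\E_k$ with unstable central fibre $E_k$, take the triangle $F_k\to E_k\to G_k$ in which $G_k$ is the Harder-Narasimhan factor of lowest phase. Define the next model by the triangle $\E_{k+1}\to\E_k\to i_*G_k$, where $i$ is the inclusion of $\{0\}\times X$. The triangle $G_k[1]\to i^*i_*G_k\to G_k$ and the octahedral axiom give a triangle
\begin{equation}
\label{flip}
G_k\lra E_{k+1}\lra F_k,
\end{equation}
and show that $E_{k+1}\to E_k$ is the composite $E_{k+1}\to F_k\to E_k$.

Suppose that the process does not stop. By \eqref{flip}, $m(E_k)$ and $\phi^+(E_k)$ do not increase and $\phi^-(E_k)$ does not decrease. So the $G_k$ have finitely many classes and phases, and their phase is eventually equal to a constant $\phi$. As $\Hom(F_k,\P(\phi))=0$, the composite $G_k\to E_{k+1}\to G_{k+1}$ is then an epimorphism in the finite length category $\P(\phi)$. After discarding finitely many steps these composites are all isomorphisms. Hence so are the composites $F_{k+1}\to E_{k+1}\to F_k$.

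Put $V=\C[[t]]$. Applying $\RHom(\V,-)$ and completing, we obtain complexes $\hat\E_k$ of $B\otimes V$-modules which are perfect over $V$. Form the triangle
\[\hat F\lra\hat\E_0\lra\hat G,\qquad \hat F=\operatorname{holim}_k\hat\E_k.\]
Homotopy limits commute with taking the cone of $t$, so its central fibre is $F_0\to E_0\to G_0$. The complex $\hat F$ is derived $t$-complete and its central fibre has finite-dimensional cohomology, so it is perfect over $V$. The same is then true of $\hat G$. Since $B\otimes V$ is noetherian of finite global dimension, the $\RHom$ complexes between these objects are perfect over $V$ and commute with base change.

Write $F\to E\to G$ for the generic fibre, over $\C((t))$. Semicontinuity gives $\Hom^{\leq0}(F,G)=0$. Moreover $\Hom^{<0}(G_0,G_0)=0$ implies that $\End(\hat G)$ is torsion-free, so $G\neq0$.

We claim that $F=0$. All three objects have finite length cohomology, so the triangle decomposes according to supports in $\operatorname{Spec}(R\otimes\C((t)))$. The object $E$ is a simple module supported at a point $p$ other than the origin. Away from $p$ we have $G\cong F[1]$, so both vanish there because $\Hom^{-1}(F,G)=0$. Near $p$ the algebra is a matrix algebra over its centre, so there is only one simple module supported at $p$. If $F\neq0$, there is therefore a nonzero map from the top cohomology of $F$ to the bottom cohomology of $G$. Since $\Hom^{\leq0}(F,G)=0$, the former lies in strictly smaller degree than the latter. Then all connecting maps in cohomology vanish and $E$ has length at least two, a contradiction.

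So $\hat F$ has finite-dimensional cohomology, killed by a power of $t$. Regard it as a complex of $B[t]$-modules. Since $t$ acts invertibly on the cone of $\E_0\to\hat\E_0$, the map $\hat F\to\hat\E_0$ lifts to $\E_0$. The cone of the lift is a model whose central fibre is the semistable object $G_0$.
\end{pf}

\subsection{An autoequivalence}

\begin{prop}
\label{transitive}
Every component of $\Stab(X)$ has the form $\Phi(\Stab^\dagger(X))$, where $\Phi$ is an autoequivalence of $\D^b(X)$ whose kernel is a $\Gamma$-equivariant family over $X$, equal to the structure sheaf of the diagonal over $X^\circ$.
\end{prop}

\begin{pf}
Choose $\sigma$ in the given component such that $Z(\gamma)\notin\R\cdot Z(\delta)$ for all $\gamma\notin\Z\delta$. Then semistable objects of class $\delta$ are stable, so there is a model $\E$ with stable central fibre.

\emph{Step 1: the kernel.} Let $H\subset\Gamma$ be the stabiliser of the fibre $\AA^1$. It is connected, and $X=\Gamma\times_H\AA^1$. Pulling back $\E$ by the action and by the projection gives two families over $H\times\AA^1$, with a tautological isomorphism $\psi$ over $t\neq0$. By Lemma \ref{invariant}, all their fibres over $t=0$ are stable of the same phase.

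The relative $\RHom$ between the two families is thus locally a complex of vector bundles in nonnegative degrees. So for some $k\in\Z$ the map $t^k\psi$ is regular and not divisible by $t$. It is then nonzero, and hence invertible, on a general fibre over $t=0$. The same holds for $t^l\psi^{-1}$ for some $l$. Composing gives $k+l=0$, so that $t^k\psi$ is an isomorphism. Restricting to the identity of $H$ gives $k=0$. The cocycle condition for $\psi$ holds over $t\neq0$, and hence everywhere.

Families without negative Ext groups satisfy smooth descent \cite{Lie}. So $\E$ is $H$-equivariant, and induces a $\Gamma$-equivariant family $\U$ over $X$. It equals the diagonal over $X^\circ$, and its fibres $\U_x$ for $x\in\PP^2$ are $\sigma$-stable of the same phase.

\emph{Step 2: the fibres are distinct.} The group $\Gamma$ is doubly transitive on $\PP^2$, so if two of these fibres are isomorphic then all are. In that case $\U|_{\PP^2\times X}\cong\OO(k)\boxtimes E$ for some $k$ and some $E\in\D$. Let $K_j$ be the pushforward to the first factor of $\U\otimes p_2^*\OO_X(j)$. It restricts to $\OO(j)$ on $X^\circ$. Hence it has rank one, and its determinant differs from $\OO_X(j)$ by a power of $\OO_X(\PP^2)=\OO_X(-3)$. But on $\PP^2$ it is a sum of shifts of $\OO(k)$, with determinant $\OO(k)$. So $k\equiv j\bmod3$ for every $j$, which is absurd.

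\emph{Step 3: the equivalence.} Here we follow \cite{BKR}. Let $\Phi$ be the functor with kernel $\U$, let $\Psi$ be its left adjoint, and let $\Q$ be the kernel of $\Psi\Phi$. The fibre of $\Q$ at $(x,y)$ is dual to $\RHom(\U_x,\U_y)$. By stability and Serre duality, $\Q$ is locally a complex of vector bundles in degrees $[-3,0]$. By Step 2, off the diagonal only the degrees $-2$ and $-1$ are needed, and there $\Q$ is supported on $\PP^2\times\PP^2$, which has codimension two. A map of vector bundles which is invertible outside codimension two is invertible. So $\Q$ is supported on the diagonal.

The diagonal has codimension three, so by the acyclicity lemma $\Q$ is a Cohen-Macaulay sheaf in degree zero. The counit maps $\Q$ to the structure sheaf of the diagonal. It is injective because it is an isomorphism over $X^\circ$, and surjective because each map $\Psi\Phi(\OO_x)\to\OO_x$ is nonzero. Thus $\Phi$ is fully faithful. Since $\omega_X$ is trivial its two adjoints agree, so its image is an orthogonal summand of the indecomposable category $\D^b(X)$. Hence $\Phi$ is an equivalence, and it preserves $\D$.

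Finally, $\Phi(\OO_x)=\U_x$, so $\Phi^{-1}(\sigma)\in\Stab^\dagger(X)$ by Theorem \ref{bm}.
\end{pf}

\section{The double plane}
\label{plane}

In this section we show that an autoequivalence $\Phi$ as in Proposition \ref{transitive} preserves $\Stab^\dagger(X)$, and deduce Theorem \ref{one}.

\subsection{A K3 surface}

Let $g\in A_6$ be very general, and put
\[C=A[w]/(w^2-g),\qquad\deg w=3.\]
Then $Y=\operatorname{Proj}C$ is a K3 surface whose Picard group is generated by $\OO_Y(1)$. Write $L=-\otimes\OO_Y(1)$ and $T=T_{\OO_Y}$. The following is a known consequence of \cite{BB}.

\begin{thm}[Bayer--Bridgeland]
\label{bb}
Every autoequivalence of $\D^b(Y)$ has the form $\theta\circ f^*$, where $f\in\Aut(Y)$ and $\theta$ lies in the group generated by $T$, $L$ and $[1]$.
\end{thm}

\begin{pf}
By \cite[Theorem 1.3]{BB}, the distinguished component $\Stab^\dagger(Y)$ is simply-connected and is preserved by all autoequivalences. Up to the action of $\GLt$, its central charges take a Mukai vector $(r,d,s)$ to $2dz-s-rz^2$, with $z$ in the upper half-plane. Spherical classes correspond to quadratic polynomials of discriminant $-4$. So by \cite[Theorem 1.1]{B2}, the quotient $\Stab^\dagger(Y)/\GLt$ is the universal cover of the complement $\mathfrak h^0$ of the orbit $\PSL(2,\Z)\cdot i$. Autoequivalences act on $\mathfrak h^0$ through $\PSL(2,\Z)$. We obtain a homomorphism
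\[\Aut\D^b(Y)\lra\pi_1^{\mathrm{orb}}\big(\mathfrak h^0/\PSL(2,\Z)\big)=\langle\rho\rangle*\Z/3,\]
where $\rho$ is the loop around the puncture $i$. The target is generated by $\rho$ and the loop around the cusp, and the latter is the image of $L$. By \cite[Theorem 12.1]{B2}, $T^2$ maps to $\rho^{\pm2}$. The centraliser of $\rho^2$ is $\langle\rho\rangle$, so $T$ maps to $\rho^{\pm1}$. Hence $\langle T,L\rangle$ surjects.

An element of the kernel acts by $\pm1$ on Mukai vectors and preserves the geometric chamber. It therefore takes skyscraper sheaves to shifts of skyscraper sheaves \cite[Lemma 10.1]{B2}. So it is a composite of an automorphism, a power of $L$ and a shift.
\end{pf}

Let $\D_{\mathrm{sg}}(C)$ be the quotient of $\D^b(\gr C)$ by the perfect complexes. Orlov's theorem \cite{Or} gives an equivalence
\[\D^b(Y)\lra\D_{\mathrm{sg}}(C),\qquad F\longmapsto\bigoplus_{k\geq1}\mathrm{R}\Gamma(Y,F(k)).\]
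Under it the simple module $\C$ corresponds to $\OO_Y[1]$, and the grading shift $(1)$ corresponds to $T\circ L$ \cite[Section 5]{BFK}. In particular, automorphisms of $Y$ fix each object $\C(j)$.

\subsection{Lifting autoequivalences}

The $\C^*$-equivariant derived category of $X$ is $\D^b(\gr A)$, and the character of $\C^*$ acts as the shift $(3)$. The equivariant kernel of $\Phi$ thus defines an autoequivalence of $\D^b(\gr A)$ commuting with $(3)$, which we also call $\Phi$. Let $\res\colon\D^b(\gr C)\to\D^b(\gr A)$ be restriction of scalars.

\begin{lemma}
\label{lift}
There is an autoequivalence $\Phi'$ of $\D^b(\gr C)$, preserving the subcategory of perfect complexes, such that $\res\Phi'(\C(j))\cong\Phi(\C(j))$ for all $j$.
\end{lemma}

\begin{pf}
The isomorphism $B\to\End(\Phi(\V))$ is $R$-linear, because $\Phi$ is the identity over $X^\circ$ and $B$ is torsion-free. Put $P_j=\Phi(A(j))$ and $P'_j=P_j\otimes_AC$. Then
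\[\Hom^*_{\gr C}(P'_i,P'_j)=\Hom^*_{\gr A}(P_i,P_j\oplus P_{j-3})=A_{j-i}\oplus A_{j-i-3}\,w=C_{j-i}.\]
These identifications respect composition, since by $R$-linearity the action of $w^2=g$ on $P_j$ is the map $\Phi(g)$. The $P'_j$ are compact generators. So by \cite[Section 9]{Ke} there is an autoequivalence $\Phi'$ of the unbounded derived category taking $C(j)$ to $P'_j$, compatibly with these identifications.

It preserves compact objects. It also preserves $\D^b(\gr C)$, which consists of those $M$ for which $\bigoplus_j\Hom^*(C(j),M)$, or equivalently $\bigoplus_j\Hom^*(P'_j,M)$, is finitely generated over $R$. Finally,
\[\Hom^*(P_i,\res\Phi'(\C(j)))=\Hom^*(C(i),\C(j)),\]
which shows that $\Phi^{-1}\res\Phi'(\C(j))\cong\C(j)$.
\end{pf}

Let $I\subset B$ be the annihilator of $S_0$, so that $B/I=\C$. The functor $\Theta=-\otimes^{\mathrm L}_BI$ is the inverse twist $T_{S_0}^{-1}$. Grading $B$ by the $\C^*$ action, we have $\gr B=\gr A$, and $\Theta$ acts on $\D^b(\gr A)$.

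\begin{lemma}
\label{twist}
There is an autoequivalence $\Theta'$ of $\D^b(\gr C)$, preserving the subcategory of perfect complexes, which satisfies $\res\circ\,\Theta'\cong\Theta\circ\res$ and induces $T^{-1}$ on $\D^b(Y)$.
\end{lemma}

\begin{pf}
Put $B'=B[w]/(w^2-g)$, so that $\gr B'=\gr C$. It is obtained from $B$ by a finite flat extension of $R$. Hence $I'=IB'$ is a tilting bimodule, and $\Theta'=-\otimes^{\mathrm L}_{B'}I'$ is an autoequivalence compatible with restriction.

The quotient $D=B'/I'=\C[w]/(w^2)$ is perfect over $B'$ on both sides. So restriction along $B'\to D$ and its left adjoint descend to an adjoint pair between the singularity categories. The graded singularity category of $D$ is $\D^b(\C)$, generated by the simple module. Therefore in $\D_{\mathrm{sg}}(C)$ the triangle $\Theta'(M)\to M\to M\otimes^{\mathrm L}_{B'}D$ becomes
\[\Theta'(M)\lra M\lra\Hom^*(M,\C)^\vee\otimes\C,\]
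with the second map the unit of adjunction. So $\Theta'$ agrees with $T^{-1}$ on objects, and this determines an autoequivalence of $\D^b(Y)$.
\end{pf}

\subsection{Recognising simple modules}

The next result shows that for our purposes nothing is lost on passing to $Y$. The reason is that the equation of $Y$ is a sum of products of elements of degree three.

\begin{prop}
\label{simple}
Let $M\in\D^b(\gr C)$ have finite length cohomology, and suppose that $\res M$ defines a spherical object of $\D$. If $M\cong\C(j)$ in $\D_{\mathrm{sg}}(C)$, then $\dim_\C H^*(M)=1$.
\end{prop}

\begin{pf}
Put $\tilde A=A[w]$, and let $(F,d)$ be the minimal graded free resolution of $M$ over $\tilde A$. There is a triangle
\[\RHom_{\gr\tilde A}(M,M(3k))\lra\RHom_{\gr A}(M,M(3k))\lra\RHom_{\gr A}(M,M(3k+3)).\]
Since $\res M$ is spherical, it follows that
\begin{equation}
\label{vanish}
\Hom^i_{\gr\tilde A}(M,M(3k))=0\quad\text{for }i\leq0\text{ and }k>0.
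\end{equation}

We first resolve $M$ over $C$ by the method of Shamash and Eisenbud \cite[Section 7]{Ei}. Write $w^2-g=\sum_la_lf_l$ with $a_l,f_l\in\tilde A_3$, and introduce commuting variables $u_l$. There are maps $s_\nu\colon F\to F(3|\nu|)$ of cohomological degree $1-2|\nu|$, indexed by multi-indices $\nu$, such that
\[s_0=d,\qquad\Big(\sum_\nu s_\nu u^\nu\Big)^2=\sum_lf_lu_l.\]
Indeed, they can be constructed by induction on $|\nu|$, since the obstruction lies in the group $\Hom^{2-2|\nu|}(M,M(3|\nu|))$, which vanishes by \eqref{vanish}. Put $d_i=\sum_{|\nu|=i}a^\nu s_\nu$. Then
\[G=\bigoplus_{k\geq0}(F\otimes_{\tilde A}C)(-6k)[2k]\]
is a complex of free $C$-modules, in which $d_i$ maps the $k$th summand to the $(k-i)$th.

The natural map $F\to G$ is a quasi-isomorphism. To see this, replace each $F\otimes C$ by the cone of $w^2-g$ on $F$; all copies of $F$ but the first then cancel in pairs. The resolution $F\to M$ extends over $G$ one summand at a time, because the obstructions lie in the groups $\Hom^{1-2k}(M,M(6k))$, which again vanish by \eqref{vanish}. So $G$ is a free resolution of $M$ over $C$. It is minimal, and in fact the entries of $d_i$ for $i>0$ have degree at least three.

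For a minimal complex of graded free modules over $\tilde A$ or $C$, let $\lin$ denote the complex of free $A$-modules obtained by keeping only the matrix entries of degree one. This operation takes isomorphic complexes to isomorphic complexes. We have shown that
\[\lin G=\bigoplus_{k\geq0}(\lin F)(-6k)[2k].\]
Hence
\[\dim H^*(\lin F)=\dim H^i(\lin G)+\dim H^{i+1}(\lin G)\quad\text{for }i\ll0.\]
Objects which are isomorphic in $\D_{\mathrm{sg}}(C)$ have minimal resolutions which agree in sufficiently negative degrees. So this number is the same for $M$ as for $\C(j)$. In the latter case $F$ is the Koszul complex on $x_1,x_2,x_3,w$, and $\lin F$ is two copies of the Koszul complex on $x_1,x_2,x_3$. The number is therefore two.

Finally, $\lin F$ is the associated graded complex of $F/wF$ for the filtration whose $p$th step in cohomological degree $i$ is $(x_1,x_2,x_3)^{p+i}(F/wF)^i$. This filtration is finite in each internal degree, so $\dim H^*(F/wF)\leq2$. But $F/wF$ is the cone of $w\colon M(-3)\to M$, and this map is zero by \eqref{vanish}. Thus $\dim H^*(M)\leq1$, and equality holds because $M\neq0$.
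\end{pf}

\subsection{Proof of Theorem \ref{one}}

Take a component of $\Stab(X)$, and write it as $\Phi(\Stab^\dagger(X))$ as in Proposition \ref{transitive}. The functor $\Phi'$ of Lemma \ref{lift} induces an autoequivalence of $\D^b(Y)$. The functors $\Theta'$ and $(1)$ induce $T^{-1}$ and $T\circ L$. So by Theorem \ref{bb} there is a word $\theta'$ in $\Theta'$, $(1)$, $[1]$ and their inverses such that $\theta'\Phi'$ acts on $\D^b(Y)$ by an automorphism of $Y$. In particular
\[\theta'\Phi'(\C(j))\cong\C(j)\quad\text{in }\D_{\mathrm{sg}}(C).\]

Let $\theta$ be the same word in $\Theta$, $(1)$ and $[1]$. It acts on both $\D^b(\gr A)$ and $\D$. It preserves $\Stab^\dagger(X)$, by Theorem \ref{bm} and because $(1)$ preserves the heart $\A$. By Lemmas \ref{lift} and \ref{twist},
\[\res\theta'\Phi'(\C(j))\cong\theta\Phi(\C(j)),\]
and this defines a spherical object of $\D$. Proposition \ref{simple} now shows that $\theta\Phi$ takes each $S_i$ to a shift of a simple object of $\A$.

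The three images generate $\K(\D)$, so in some order they are $S_0[n_0]$, $S_1[n_1]$ and $S_2[n_2]$. There are no maps of degree $\leq0$ between distinct ones. Hence $n_i\geq n_j$ whenever $\Hom^1(S_i,S_j)\neq0$. The Ext-quiver is an oriented cycle, so the $n_i$ are equal, and $\theta\Phi(\A)=\A[n_0]$. Therefore $\theta\Phi$ preserves $\Stab^\dagger(X)$, and so does $\Phi$. This proves that $\Stab(X)=\Stab^\dagger(X)$.

This manifold is simply-connected by Theorem \ref{bm}, and has no homology in degrees $\geq2$ by Theorem \ref{two}. By the theorems of Hurewicz and Whitehead it is contractible. It is diffeomorphic to the product of $\R^2$ with the contractible open four-manifold $\Stab(X)/\C$, and such a product is diffeomorphic to $\R^6$ by a theorem of Stallings \cite{St}.
\qed

\end{document}
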